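\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=magenta,linkcolor=violet]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\AF}{\mathsf{AF}}
\newcommand{\NL}{\mathsf{NL}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\scalprod}[1]{\left\langle#1\right\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\title[Sharp spectral gap for reversible circuits]{Sharp spectral gap estimates for\\random reversible circuits and\\substitution--permutation networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider random circuits on $n$ bits made of two-bit and three-bit reversible gates, placed with arbitrary rates. By combining a spectral gap for the affine gates with a coercivity estimate for the nonlinear gates on affine-invariant vectors, we determine up to an absolute constant the gap of the induced walk on $k$-tuples of distinct strings. For all $4\le k\le 2^n-2$, it is the smaller of the minimum cut and the total rate of the three-bit gates. In particular, the gap of the all-to-all and nearest-neighbor models has order $1/n$, uniformly in $k$. We deduce that brickwork circuits, as well as ciphers of AES type with a fixed S-box and independent round keys, are $\varepsilon$-approximately $k$-wise independent after $O(nk+\log(1/\varepsilon))$ layers or rounds.
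\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\noindent This paper determines the order of the spectral gap of random reversible circuits, for every placement of the gates and uniformly in the number of inputs that are followed. The problem goes back to Gowers \cite{Gow}, who studied how many random local operations are needed before a permutation of the discrete cube looks uniform to an observer who evaluates it at a limited number of points.

\smallskip
In the simplest setting, a gate selects three of the $n$ coordinates, or wires, of $\Omega=\F_2^n$ and applies a permutation of $\F_2^3$ to them. If the wires and the permutation are chosen uniformly, composing independent gates produces a random walk on the alternating group $\Alt(\Omega)$. Feeding $k$ distinct strings into the circuit gives a reversible Markov chain, whose transition matrix we write as $1-H$. Its relaxation is governed by the best constant $\lambda_k$ in
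\begin{equation}\label{eq:intro}
\scalprod{H\psi,\psi}\ge\lambda_k\norm{\psi-\Pi\psi}^2,
\end{equation}
where $\Pi$ is the projection onto the constants. Indeed, after $O\big(\lambda_k^{-1}(nk+\log(1/\varepsilon))\big)$ gates, every $k$-tuple of outputs has its uniform probability up to a factor $1\pm\varepsilon$. A given wire is touched with probability $3/n$, so that $\lambda_k=O(1/n)$. The question is whether some correlation among the $k$ strings decays more slowly than this.

\smallskip
Gowers proved a lower bound on $\lambda_k$ that is inverse polynomial in $n$ and $k$. It was improved by Hoory, Magen, Myers and Rackoff \cite{HMMR}, and then by Brodsky and Hoory \cite{BroHoo}, who reached the order $1/(n^2k)$. He and O'Donnell \cite{HeODo} obtained $1/(nk)$ up to logarithms of $k$, even for nearest-neighbor gates. The dependence on $k$ was removed by Chen, Haah, Haferkamp, Liu, Metger and Tan \cite{CHHLMT}. Using Kassabov's expanders for alternating groups \cite{Kas1}, they showed that $\lambda_k\ge cn^{-3}$ for all $k$, and that $\lambda_k\ge n^{-1}/\mathrm{polylog}(n,k)$ for $k$ up to about $2^{n/6.1}$. To our knowledge these are the best available bounds, and they leave the order of $\lambda_k$ undetermined. The analogous question for quantum circuits was recently answered by Baer and Haah \cite{BaeHaa}, and exact values were then computed by Dong and Fan \cite{DonFan}. Those results use gates that create superpositions and do not apply to walks on $\Alt(\Omega)$. We also mention that, for the weaker requirement of a small total variation error, logarithmic Sobolev inequalities give shorter circuits in a range of $k$ \cite{GreHePel}. We do not address that question.

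\smallskip
A related problem arises for block ciphers. There the gates are fixed and public, and randomness enters only through the addition of round keys. Liu, Tessaro and Vaikuntanathan \cite{LiuTesVai} proposed to prove the $k$-wise independence of substitution--permutation networks such as AES under independent round keys, and they did so for $k=2$. Larger $k$ were reached in \cite{LPTV} for networks with secret random S-boxes, which can be imitated with the AES S-box if most mixing layers are deleted. For $k>2$, we know of no bound polynomial in $n$ and $k$ for a network that keeps a fixed S-box and all of its mixing layers.

\smallskip
Our aim is to answer both questions. We prove that $\lambda_k$ in \eqref{eq:intro} has order $1/n$ for all $2\le k\le 2^n-2$. This is a special case of a two-sided estimate that holds for arbitrary rates of two-bit and three-bit gates. We then deduce that four rounds of a network of AES type contract by a factor that depends neither on the block length nor on $k$.

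\smallskip
The plan of the proof comes from kinetic theory. Bondesan and Tang \cite{BonTan}, building on \cite{BriDau,DJMZ}, bound the gap of a linearized Boltzmann operator that is the sum of an elastic and a chemical part. The elastic part has a gap, but its kernel is too large because it conserves each species. They evaluate the chemical part only on this kernel, and they keep so small a fraction of it that the resulting error is absorbed by the elastic gap. Reversible circuits have the same structure: affine gates conserve every affine relation among the inputs, and nonlinear gates destroy these relations. On the kernel of the affine part, every affine change of variables is free. The geometry of the circuit then disappears, and a single nonlinear gate can be moved to wherever it is needed.

\smallskip
This plan requires two coercivity estimates. We obtain both from the method of angles between subgroups, due to Dymara and Januszkiewicz \cite{DymJan} and developed in \cite{ErsJai,Kas2}; see \cite{FanNacWer} for its counterpart in spin chains. The closest precedent is the work of Caprace and Kassabov \cite{CapKas}. They apply this method to cyclic families of polynomial transvections over $\F_p$, with $p$ large compared to the degrees, and obtain groups with property (T) that have alternating quotients. Our Lemma \ref{lemma:angles} is a variant of that computation, with blocks of bits in place of a large field.

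\medskip
Section 2 describes the circuits, their conserved quantities and the networks that we consider. Section 3 recalls the results that we use and states our three theorems. The spectral gap estimate is proved in Section 4, and its consequences in Section 5.

\section{The circuit model}

\noindent Throughout, $n\ge4$, $[n]=\{1,\dots,n\}$, $\Omega=\F_2^n$ and $G=\Alt(\Omega)$. For $e\subset[n]$ with $|e|\in\{2,3\}$, let $G_e$ be the group of all permutations of $\F_2^e$, acting on $\Omega$ through the wires of $e$. A permutation that ignores some wire is even, so $G_e\subset G$. An \emph{architecture} is a collection of rates $w_e\ge0$, indexed by the pairs and triples of $[n]$. At rate $w_e$, the circuit applies a uniformly random element of $G_e$.

\medskip
\noindent\textbf{The affine component.} Let $A\subset G$ be the group of invertible affine maps of $\Omega$. It is generated by the NOT gates $x_i\mapsto x_i+1$ and the CNOT gates $x_i\mapsto x_i+x_j$. All $24$ permutations of $\F_2^2$ are affine, so $G_p\subset A$ for every pair $p$. The transport of information across the circuit is measured by the minimum cut
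\begin{equation*}
\kappa=\min_{\emptyset\ne S\subsetneq[n]}\ \sum_{e\,:\ e\cap S\ne\emptyset,\ e\setminus S\ne\emptyset}w_e .
\end{equation*}

\medskip
\noindent\textbf{The nonlinear component.} For a triple $e=\{i,j,l\}$, the group $G_e$ also contains the Toffoli gate $x_i\mapsto x_i+x_jx_l$, which is not affine. The total rate of such groups is
\begin{equation*}
\nu=\sum_{|e|=3}w_e .
\end{equation*}

\medskip
\noindent\textbf{Conserved relations and equilibria.} For $k\le2^n-2$, let $\Omega^{(k)}$ be the set of $k$-tuples $(x^1,\dots,x^k)$ of distinct strings. The group $G$ is transitive on $\Omega^{(k)}$. In contrast, two tuples lie in the same orbit of $A$ exactly when they satisfy the same relations $\sum_{i\in J}x^i=0$ with $|J|$ even. Hence $A$ is transitive for $k\le3$, while for $k\ge4$ it has additional invariants, such as the indicator of $x^1+x^2+x^3+x^4=0$. A random permutation $\pi$ of $\Omega$ is called \emph{$\varepsilon$-approximately $k$-wise independent} if
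\begin{equation}\label{eq:kwise}
\Big|\,|\Omega^{(k)}|\ \mathbb{P}(\pi\mathbf{x}=\mathbf{y})-1\Big|\le\varepsilon,\qquad\forall\,\mathbf{x},\mathbf{y}\in\Omega^{(k)} .
\end{equation}

\medskip
\noindent\textbf{Substitution--permutation networks.} Here the wires are grouped into \emph{cells} of $b$ bits, and the cells into \emph{columns} of $r$ cells. One round is the fixed permutation $R=M\circ P\circ\Sigma$. The map $\Sigma$ applies a permutation $\sigma$ of $\F_2^b$, the S-box, to each cell. The map $P$ permutes the cells, and $M$ applies a matrix $M_0\in\GL_{br}(\F_2)$ to each column. The cipher with $s$ rounds is
\begin{equation}\label{eq:cipher}
x\mapsto R\big(y_s+\cdots+R(y_2+R(y_1+x))\cdots\big),
\end{equation}
where the keys $y_1,\dots,y_s\in\Omega$ are independent and uniform.

\medskip
\noindent\textbf{Assumptions on the network.} We require each of the three layers to be nondegenerate.
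\begin{enumerate}[leftmargin=1.5cm]
\item[(SP1)] We have $b\ge4$, and the translations of $\F_2^b$ together with their conjugates by $\sigma$ generate $\Alt(\F_2^b)$.
\item[(SP2)] We have $r\ge2$, and none of the $r^2$ blocks of size $b\times b$ of $M_0$ is zero.
\item[(SP3)] No nonempty proper union of columns is mapped by $P$ onto a union of columns.
\end{enumerate}

\begin{remark}\label{remark:AES}
These assumptions hold for the round function of AES, where $b=8$ and $r=4$, extended to any number of columns by letting $P$ rotate the four rows by $0,1,2,3$ positions. Condition (SP1) is Lemma \ref{lemma:inverse} below. Condition (SP2) holds because the MixColumns matrix has no zero entry over $\F_{256}$. For (SP3), a set of columns whose image is a union of columns must be invariant under rotation by one position.
\end{remark}

\section{Main results}

\noindent We first fix the notation and collect the facts on which the proofs rest. We then state the results and explain how the main estimate is obtained.

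\medskip
\noindent\textbf{Notations.} Let $V$ be a finite-dimensional unitary representation of $G$. For a subgroup $K\subset G$, we denote by $\Pi_K=|K|^{-1}\sum_{g\in K}g$ the orthogonal projection onto the space $V^K$ of fixed vectors, and we set $h_K=1-\Pi_K$ and $h_e=h_{G_e}$. Inequalities between operators are understood in the sense of quadratic forms. The generator of the circuit is $-H$, where
\begin{equation*}
H=\sum_e w_eh_e .
\end{equation*}
For $V=\ell^2(\Omega^{(k)})$, the space $V^G$ consists of the constants, and $\lambda_k$ denotes the smallest eigenvalue of $H$ on its orthogonal complement.

\medskip
\noindent\textbf{Elementary properties of the projections.} We use two facts repeatedly.
\begin{enumerate}[leftmargin=1.5cm]
\item[(P1)] If $K\subset K'$, then $h_K\le h_{K'}$. If $K_1,\dots,K_m$ commute with each other and generate $K$, then $\Pi_K=\prod_i\Pi_{K_i}$ and hence $h_K\le\sum_ih_{K_i}$.
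\item[(P2)] For $g\in K$ we have $\norm{g\psi-\psi}\le2\norm{h_K\psi}$, with equality if $K=\{1,g\}$. Conversely, $\norm{h_K\psi}\le\max_{g\in K}\norm{g\psi-\psi}$. The function $g\mapsto\norm{g\psi-\psi}$ is subadditive. Therefore, if every element of $K$ is a product of at most $\ell$ elements of $K_1\cup\dots\cup K_m$, then $h_K\le4\ell^2\sum_ih_{K_i}$.
\end{enumerate}
Recall also that $\norm{\Pi+\Pi'}\le1+\norm{\Pi\Pi'}$ for any two orthogonal projections.

\medskip
\noindent\textbf{Known results.} We quote the following four statements.
\begin{enumerate}[leftmargin=1.5cm]
\item[(K1)] For $n\ge4$, the NOT, CNOT and Toffoli gates generate $\Alt(\F_2^n)$ \cite{SPMH}. Since $A$ contains the permutations of the wires, $A$ and any one Toffoli gate generate $G$.
\item[(K2)] A multigraph with edge connectivity at least $2m$ has $m$ edge-disjoint spanning trees \cite{Nas,Tut}. By scaling and approximation, if all cuts of a graph with edge weights $u_p$ have weight at least $\kappa$, then there are numbers $a_{\mathcal T}\ge0$, indexed by the spanning trees, with $\sum_{\mathcal T}a_{\mathcal T}=\kappa/2$ and $\sum_{\mathcal T\ni p}a_{\mathcal T}\le u_p$ for all $p$.
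\item[(K3)] Let $h_1,\dots,h_m$ be orthogonal projections, each commuting with all but at most $D\ge1$ of the others. If $\sum_ih_i\ge\gamma$ on a subspace invariant under all the $h_i$, then $\norm{(1-h_m)\cdots(1-h_1)}^2\le(1+\gamma/D^2)^{-1}$ on that subspace. This is the detectability lemma, in the form given in \cite{AnsAraVid}.
\item[(K4)] An irreducible proper subgroup of $\GL_m(\F_2)$ that is generated by transvections preserves a nondegenerate alternating form \cite{McL}.
\end{enumerate}

\medskip
\noindent\textbf{Statement of the results and strategy of the proof.} Our main result is the following.

\begin{theorem}\label{theorem:gap}
There is an absolute constant $c>0$ such that, for every $n\ge4$, every architecture and every representation $V$ of $G$,
\begin{equation}\label{eq:gap}
\scalprod{H\psi,\psi}\ge c\,\min\{\kappa,\nu\}\,\norm{\psi-\Pi_G\psi}^2,\qquad\forall\,\psi\in V .
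\end{equation}
Moreover,
\begin{equation*}
c\kappa\le\lambda_k\le\kappa\quad(k=2,3),\qquad c\min\{\kappa,\nu\}\le\lambda_k\le\min\{\kappa,\nu\}\quad(4\le k\le2^n-2).
\end{equation*}
For $n\ge25$ one can take $c=10^{-11}$.
\end{theorem}

If only three-bit gates are used, then $\nu\ge\kappa$. The uniform distribution on all triples has $\kappa=3/n$, and the uniform distribution on the triples $\{i,i+1,i+2\}$ has $\kappa=1/(n-2)$. In both models the gap therefore has order $1/n$ for all $2\le k\le2^n-2$.

\smallskip
In the next two statements, $2\le k\le2^n-2$ and $0<\varepsilon<1$.

\begin{theorem}\label{theorem:circuits}
There is an absolute constant $C$ with the following properties.
\begin{enumerate}[leftmargin=1cm]
\item[(i)] If $\sum_ew_e=1$ and $\kappa,\nu>0$, a circuit of at least $C\big(nk+\log(1/\varepsilon)\big)/\min\{\kappa,\nu\}$ independent random gates is $\varepsilon$-approximately $k$-wise independent.
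\item[(ii)] Let $\mathcal E$ be a family of pairs and triples that connects all the wires and contains at least one triple, and suppose that each wire lies in at most $\Delta$ members of $\mathcal E$. A sweep applies independent uniform gates to all members of $\mathcal E$, in a fixed order. Then a circuit of at least $C\Delta^2\big(nk+\log(1/\varepsilon)\big)$ independent sweeps is $\varepsilon$-approximately $k$-wise independent.
\end{enumerate}
\end{theorem}

Part (ii) covers brickwork circuits in any fixed dimension, for which a sweep has bounded depth.

\begin{theorem}\label{theorem:SPN}
Assume {\normalfont(SP1)--(SP3)}, and let $T$ be the group of translations of $\Omega$. There is a constant $\theta<1$, depending only on $b$ and $r$, such that $\norm{(R\,\Pi_T)^4h_G}\le\theta$ in every representation of $G$. Consequently, the cipher \eqref{eq:cipher} is $\varepsilon$-approximately $k$-wise independent as soon as $s\ge C(b,r)\big(nk+\log(1/\varepsilon)\big)$.
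\end{theorem}

To prove \eqref{eq:gap}, we extract two operators from $H$. For a pair $p$, put $u_p=\sum_{e\supset p}w_e$, where the sum includes $e=p$, and define
\begin{equation}\label{eq:parts}
H^\AF=\frac13\sum_{|p|=2}u_ph_p,\qquad H^\NL=\sum_{|e|=3}w_eh_e .
\end{equation}
By (P1), both are bounded above by $H$. The first controls the distance from $\psi$ to $V^A$, with a constant proportional to $\kappa$. The second need not control anything on the whole space, since it may involve only three wires. On $V^A$, however, it controls the distance to $V^G$, with a constant proportional to $\nu$. As in \cite{BonTan}, we replace $\psi$ by $\Pi_A\psi$ in a small multiple of $H^\NL$, and we pay for this replacement with $H^\AF$.

\begin{remark}\label{remark:sharp}
For the all-to-all model, Theorem \ref{theorem:circuits} requires $O(n^2k)$ gates when $\varepsilon=1/2$. This is optimal up to a factor $\log k$ whenever $j=\lceil\log_2k\rceil\le n/6$. Indeed, take $k$ distinct strings that agree outside a set of $j$ wires. With probability at least $(1-3j/n)^s\ge e^{-6js/n}$, none of the first $s$ gates touches these wires, and then the output is one of at most $2^n$ tuples. Since $|\Omega^{(k)}|\ge2^{(n-1)k}$, condition \eqref{eq:kwise} forces $e^{-6js/n}\le2^{n+1-(n-1)k}$. Hence $s$ is at least of order $n^2k/\log k$.
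\end{remark}

\section{Proof of Theorem \ref{theorem:gap}}

\noindent\textbf{Preliminaries on elementary subgroups.} Split $[n]$ into blocks $I_1,\dots,I_m$, each containing at least five wires. Put $W_j=\F_2^{I_j}$ and write a string as $x=(x_1,\dots,x_m)$ with $x_j\in W_j$. For $J\subset\{1,\dots,m\}$ and $j\notin J$, let $E(j;J)$ be the abelian group of the maps
\begin{equation*}
x_j\mapsto x_j+f\big((x_i)_{i\in J}\big),\qquad f:\prod_{i\in J}W_i\to W_j\ \text{ multilinear},
\end{equation*}
which leave the other blocks unchanged. For $J=\emptyset$, the function $f$ is a constant. When $|J|=0,1,2$, this group is generated by commuting NOT, CNOT or Toffoli gates respectively, and so it lies in $G$.

\smallskip
We say that $E(j;J)$ \emph{feeds} $E(j';J')$ if $j\in J'$. Two such groups commute if neither feeds the other. A family of these groups, all with $|J|\le2$, is \emph{admissible} if the following two conditions hold.
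\begin{enumerate}[leftmargin=1.5cm]
\item[(A1)] Whenever a member $E(j;J)$ feeds a member $E(j';J')$, we have $j'\notin J$ and $J\cap J'=\emptyset$.
\item[(A2)] Each member feeds or is fed by at most four others in total.
\end{enumerate}

\begin{lemma}\label{lemma:angles}
If an admissible family $\mathcal F$ generates the group $K$, then $\sum_{X\in\mathcal F}h_X\ge\frac14h_K$.
\end{lemma}

\begin{proof}
Suppose that $Y=E(j;J)$ feeds $X=E(j';J')$. Set
\begin{equation*}
U=\bigotimes_{i\in J}W_i,\qquad U'=\Hom\Big(\bigotimes_{i\in J'\setminus\{j\}}W_i,\ W_{j'}\Big),
\end{equation*}
where an empty tensor product is $\F_2$. Then $Y\cong\Hom(U,W_j)$ and $X\cong\Hom(W_j,U')$. The commutator of $f\in X$ and $f'\in Y$ adds to $x_{j'}$ the function obtained by substituting $f'$ for the argument $x_j$ of $f$. By (A1), it is the element $f\circ f'$ of
\begin{equation*}
Z=E\big(j';(J\cup J')\setminus\{j\}\big)\cong\Hom(U,U').
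\end{equation*}
These commutators generate $Z$. Moreover $Z$ commutes with $X$ and $Y$, since it neither feeds them nor is fed by them.

\smallskip
Decompose $V$ into the eigenspaces of $Z$, which are invariant under $X$ and $Y$. On the eigenspace of the trivial character, $X$ and $Y$ commute, so that $h_Xh_Y+h_Yh_X\ge0$. Any other character has the form $z\mapsto(-1)^{\operatorname{tr}(Bz)}$, with $0\ne B\in\Hom(U',U)$. On its eigenspace, an element $f\in X$ sends each vector fixed by $Y$ to a vector on which $Y$ acts by the character $f'\mapsto(-1)^{\operatorname{tr}(Bff')}$. This character is nontrivial unless $Bf=0$. Thus $\Pi_Yf\,\Pi_Y=0$ unless $Bf=0$, and the proportion of such $f$ is $2^{-\operatorname{rank}(B)\dim W_j}\le1/32$. Averaging over $f$ gives
\begin{equation*}
\norm{\Pi_X\Pi_Y}^2=\norm{\Pi_Y\Pi_X\Pi_Y}\le\frac1{32}
\end{equation*}
on this eigenspace. There we have $h_X+h_Y\ge1-\delta$ with $\delta=32^{-1/2}$, and hence $(h_X+h_Y)^2\ge(1-\delta)(h_X+h_Y)$. Expanding the square, we find on every eigenspace, and so on $V$, that
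\begin{equation*}
h_Xh_Y+h_Yh_X\ge-\delta\,(h_X+h_Y).
\end{equation*}

Now let $Q=\sum_{X\in\mathcal F}h_X$. Commuting pairs contribute nonnegative terms to $Q^2$, so (A2) yields $Q^2\ge(1-4\delta)Q$. The nonzero eigenvalues of $Q$ are therefore at least $1-1/\sqrt2>1/4$, and its kernel is $V^K$.
\end{proof}

For $m\ge3$, we shall use the \emph{cyclic family}
\begin{equation}\label{eq:cyclic}
X_0=E(1;\emptyset),\qquad X_j=E(j;\{j+1\})\quad(1\le j<m),\qquad X_m=E(m;\{1\}).
\end{equation}
Here $X_{j+1}$ feeds $X_j$ for $1\le j<m$, and both $X_1$ and $X_0$ feed $X_m$. This family is admissible, and it generates $A$. Indeed, taking commutators along the cycle produces $E(j;\{l\})$ for all $j\ne l$, and so all CNOT gates between different blocks. A CNOT gate inside a block is a commutator of two of these. Finally, $X_0$ supplies a nonzero translation, whose linear conjugates are all the others.

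\medskip
The rest of the proof has five steps, and we assume $n\ge25$ in the first four. In \textbf{Step 1} we fit the cyclic family into a spanning tree and obtain the gap of $H^\AF$. In \textbf{Step 2} we bound the error made by replacing $\psi$ with $\Pi_A\psi$ in $H^\NL$. In \textbf{Step 3} we prove that $H^\NL$ is coercive on $V^A$ modulo $V^G$. These estimates are combined in \textbf{Step 4}, while \textbf{Step 5} treats small $n$ and the upper bounds.

\medskip
\noindent\textbf{Step 1 -- Spectral gap of the affine component.} We first show that, for every spanning tree $\mathcal T$ on $[n]$,
\begin{equation}\label{eq:tree}
h_A\le8\cdot10^4\sum_{p\in\mathcal T}h_p .
\end{equation}
We order the wires as in the classical proof that the cube of a tree is Hamiltonian \cite{Sek}. Consider a closed depth-first tour of $\mathcal T$, which crosses each edge twice, and mark the root at time $0$. At each odd time $t$ the tour is at odd depth. If the next step descends, mark the vertex it reaches, at time $t+1$. If it ascends, mark the vertex it leaves, at time $t$. Every vertex is marked exactly once, and cyclically consecutive marks are at most three steps apart.

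\smallskip
Cut the resulting cyclic order into consecutive blocks $I_1,\dots,I_m$ of five or six wires, and form the family \eqref{eq:cyclic}. Let $\mathcal T_j$ be the set of edges crossed by the tour between the first mark of $I_j$ and the last mark of the next block. This portion of the tour has at most $33$ steps. Each step belongs to at most two such portions, so each edge lies in at most four of the sets $\mathcal T_j$.

\smallskip
For $1\le j\le m$, the group $X_j$ is generated by at most $36$ commuting CNOT gates. The two wires of such a gate $g$ are joined by a path in $\mathcal T_j$. We can realize $g$ by swapping one wire along this path, applying a CNOT gate on the last edge, and undoing the swaps. Each edge is used at most twice, so (P2) and the Cauchy--Schwarz inequality give
\begin{equation*}
\norm{h_{\{1,g\}}\psi}^2=\frac14\norm{g\psi-\psi}^2\le\Big(2\sum_{p\in\mathcal T_j}\norm{h_p\psi}\Big)^2\le132\sum_{p\in\mathcal T_j}\norm{h_p\psi}^2 .
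\end{equation*}
By (P1), $h_{X_j}\le36\cdot132\sum_{p\in\mathcal T_j}h_p$. The group $X_0$ is generated by commuting NOT gates, each contained in $G_p$ for a tree edge $p$ at its wire, so that $h_{X_0}\le2\sum_{p\in\mathcal T}h_p$. Lemma \ref{lemma:angles} now yields
\begin{equation*}
h_A\le4\sum_{j=0}^mh_{X_j}\le4\,(4\cdot36\cdot132+2)\sum_{p\in\mathcal T}h_p,
\end{equation*}
which proves \eqref{eq:tree}.

\smallskip
If a pair or a triple crosses a cut, then so does at least one pair contained in it. Hence every cut has weight at least $\kappa$ for the weights $u_p$ of \eqref{eq:parts}. Multiplying \eqref{eq:tree} by the numbers $a_{\mathcal T}$ of (K2) and summing, we obtain $\frac\kappa2h_A\le8\cdot10^4\cdot3H^\AF$. Therefore
\begin{equation}\label{eq:affine gap}
H^\AF\ge\lambda_\AF\,h_A,\qquad\lambda_\AF=\frac{\kappa}{5\cdot10^5}.
\end{equation}

\medskip
\noindent\textbf{Step 2 -- Control of the component orthogonal to the affine equilibria.} Write $\psi=\varphi+\psi^\perp$, with $\varphi=\Pi_A\psi$. For each triple $e$,
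\begin{equation*}
\norm{h_e\psi}^2\ge\frac12\norm{h_e\varphi}^2-\norm{h_e\psi^\perp}^2\ge\frac12\norm{h_e\varphi}^2-\norm{\psi^\perp}^2 .
\end{equation*}
For any $\eta\in(0,1]$ we have $2H\ge H^\AF+\eta H^\NL$. Together with \eqref{eq:affine gap}, this gives
\begin{equation}\label{eq:absorption}
2\scalprod{H\psi,\psi}\ge(\lambda_\AF-\eta\nu)\norm{\psi^\perp}^2+\frac\eta2\scalprod{H^\NL\varphi,\varphi}.
\end{equation}

\medskip
\noindent\textbf{Step 3 -- Coercivity of the nonlinear component on the affine equilibria.} We claim that, for every triple $e$ and every $\varphi\in V^A$,
\begin{equation}\label{eq:kernel}
\norm{h_G\varphi}^2\le10^4\norm{h_e\varphi}^2 .
\end{equation}
We now choose five blocks, with no reference to the architecture: $I_1,\dots,I_4$ have five wires each, and $I_5$ contains the remaining ones. To the cyclic family \eqref{eq:cyclic} we add the group
\begin{equation*}
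N=E(1;\{2,4\}).
\end{equation*}
There are three new relations. The group $N$ feeds $X_5=E(5;\{1\})$, and it is fed by $X_2=E(2;\{3\})$ and $X_4=E(4;\{5\})$. Each of them satisfies (A1). The group $X_5$ is related to $X_0$, $X_1$, $X_4$ and $N$, and every other member is related to at most three groups. Thus the enlarged family is admissible, and by (K1) it generates $G$. Since $\varphi$ is fixed by $X_0,\dots,X_5$, Lemma \ref{lemma:angles} reduces to
\begin{equation}\label{eq:only N}
\norm{h_G\varphi}^2\le4\norm{h_N\varphi}^2 .
\end{equation}

Let $\tau\in G_e$ be a Toffoli gate. The invariance of $\varphi$ implies that, for all $a\in A$,
\begin{equation*}
\norm{a\tau a^{-1}\varphi-\varphi}=\norm{\tau\varphi-\varphi}\le2\norm{h_e\varphi}.
\end{equation*}
Expanding a bilinear map in coordinates writes each $g\in N$ as a product of at most $25$ maps $x\mapsto x+\alpha(x)\beta(x)v$. Here $\alpha$ is a coordinate of $x_2$, $\beta$ is a coordinate of $x_4$, and $0\ne v\in W_1$. Each such map is a conjugate of $\tau$ by a linear change of variables. Hence $\norm{g\varphi-\varphi}\le50\norm{h_e\varphi}$, and (P2) gives $\norm{h_N\varphi}\le50\norm{h_e\varphi}$. Inserting this into \eqref{eq:only N} proves \eqref{eq:kernel}. Summing over the triples, we get
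\begin{equation}\label{eq:nonlinear gap}
\scalprod{H^\NL\varphi,\varphi}\ge10^{-4}\,\nu\norm{\varphi-\Pi_G\varphi}^2,\qquad\forall\,\varphi\in V^A .
\end{equation}

\medskip
\noindent\textbf{Step 4 -- Choice of the absorption parameter.} We may assume that $\kappa,\nu>0$. Since $V^G\subset V^A$, we have $\Pi_G\varphi=\Pi_G\psi$ and
\begin{equation*}
\norm{\psi-\Pi_G\psi}^2=\norm{\psi^\perp}^2+\norm{\varphi-\Pi_G\varphi}^2 .
\end{equation*}
Choose $\eta\in(0,1]$ so that $\eta\nu=\mu:=\min\{\nu,\lambda_\AF/2\}$. Then \eqref{eq:absorption} and \eqref{eq:nonlinear gap} give
\begin{equation*}
2\scalprod{H\psi,\psi}\ge\mu\norm{\psi^\perp}^2+\frac{\mu}{2\cdot10^4}\norm{\varphi-\Pi_G\varphi}^2\ge\frac{\mu}{2\cdot10^4}\norm{\psi-\Pi_G\psi}^2 .
\end{equation*}
As $\mu\ge10^{-6}\min\{\kappa,\nu\}$, estimate \eqref{eq:gap} holds with $c=10^{-11}$. For $V=\ell^2(\Omega^{(k)})$ with $k\le3$, we have $V^A=V^G$, so \eqref{eq:affine gap} alone gives $\lambda_k\ge c\kappa$.

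\medskip
\noindent\textbf{Step 5 -- Small values of $n$ and upper bounds.} Let $4\le n\le24$. The groups $G_p$ along a spanning tree generate $A$, and $A$ together with any three-bit group $G_e$ generates $G$. All word lengths are bounded by $|G|$, so (P2) gives \eqref{eq:tree} and \eqref{eq:kernel} with larger absolute constants. The rest of the argument is unchanged.

\smallskip
For the upper bounds, let $S$ be a minimum cut and $k\ge2$. Let $f$ be the indicator of the tuples for which $x^1$ and $x^2$ agree on $S$. This function is not constant, and it is fixed by $G_e$ whenever $e$ does not cross the cut. The Rayleigh quotient of $f-\Pi_Gf$ is therefore at most $\kappa$. For $k\ge4$, the indicator of $x^1+x^2+x^3+x^4=0$ is not constant and is fixed by all two-bit gates. The same argument gives $\lambda_k\le\nu$, and Theorem \ref{theorem:gap} is proved. \qed

\section{Proof of Theorems \ref{theorem:circuits} and \ref{theorem:SPN}}

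\noindent\textbf{From operator norms to independence.} Let $\pi$ be a random element of $G$, and consider its expectation $\mathbb E[\pi]$ as an operator on $\ell^2(\Omega^{(k)})$. The entries of $\mathbb E[\pi]h_G=\mathbb E[\pi]-\Pi_G$ are the numbers $\mathbb P(\pi\mathbf x=\mathbf y)-|\Omega^{(k)}|^{-1}$. Hence \eqref{eq:kwise} holds as soon as
\begin{equation}\label{eq:criterion}
2^{nk}\norm{\mathbb E[\pi]h_G}\le\varepsilon .
\end{equation}

\medskip
\noindent\textbf{Random circuits.} In case (i) of Theorem \ref{theorem:circuits}, the expectation of one gate is the nonnegative operator $1-H$. By \eqref{eq:gap}, its norm on $(V^G)^\perp$ is at most $1-c\min\{\kappa,\nu\}$. In case (ii), give rate $1$ to each member of $\mathcal E$. Then $\kappa,\nu\ge1$, so that $\sum_{e\in\mathcal E}h_e\ge c\,h_G$. Each $h_e$ commutes with all but at most $3\Delta$ of the others. By (K3), the expectation of one sweep has squared norm at most $(1+c/(9\Delta^2))^{-1}$ on $(V^G)^\perp$. In both cases, taking powers and applying \eqref{eq:criterion} proves Theorem \ref{theorem:circuits}. \qed

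\medskip
\noindent\textbf{Preliminaries on the S-box and the mixing matrix.} We need two facts about groups of bounded size. The first justifies Remark \ref{remark:AES}; the transposition in its proof is the one used in Zieve's proof of a theorem of Carlitz \cite{Zie}.

\begin{lemma}\label{lemma:inverse}
Let $q=2^b$ with $b\ge4$, and let $\iota(x)=x^{q-2}$ on $\F_q$. For every invertible $\F_2$-affine map $a$, the S-box $\sigma=a\circ\iota$ satisfies {\normalfont(SP1)}.
\end{lemma}

\begin{proof}
Let $T_*$ be the group of translations of $\F_q$, so that $\sigma^{-1}T_*\sigma=\iota T_*\iota$. The group generated by $T_*$ and $\iota T_*\iota$ consists of even permutations and has index at most two in the group $L$ generated by $T_*$ and $\iota$. It is thus enough to show that $L=\Sym(\F_q)$.

The map $x\mapsto\iota(x+1)$ exchanges $0$ and $1$, and its cube fixes all other points. Hence $L$ contains the transposition $(0\ 1)$. Write $x\sim y$ if $x=y$ or $(x\ y)\in L$. This equivalence relation is invariant under $L$. Its classes are therefore the cosets of an additive subgroup $W$, with $1\in W$ and $\iota(W)=W$. We must show that $W=\F_q$.

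Suppose not. For $x\notin W$ we have $x\sim x+1$, whence $x^{-1}+(x+1)^{-1}=(x^2+x)^{-1}\in W$ and so $x^2+x\in W$. The complement of $W$ generates $\F_q$ additively, and $x\mapsto x^2+x$ is additive. Thus $W$ contains the image of this map, which is the hyperplane of elements of trace zero, and so it equals this hyperplane. The nonzero elements of $W$ are then the roots of $1+x+x^3+\dots+x^{q/2-1}$, whose exponents are the numbers $2^i-1$. Since $\iota(W)=W$, this polynomial equals its reciprocal. But it contains the term $x$ and not the term $x^{q/2-2}$, a contradiction.
\end{proof}

\begin{lemma}\label{lemma:column}
Let $b\ge4$ and assume {\normalfont(SP2)}. Then $\Alt(\F_2^b)^r$, acting cell by cell, and its conjugate by $M_0$ generate $\Alt(\F_2^{br})$.
\end{lemma}

\begin{proof}
The first group contains $\Lambda=\GL_b(\F_2)^r$, all the translations, and a Toffoli gate. By (K1), it suffices to show that $\Lambda$ and $M_0\Lambda M_0^{-1}$ generate $\GL_{br}(\F_2)$. The subspaces invariant under $\Lambda$ are the sums of cells. A nonzero subspace invariant under $M_0\Lambda M_0^{-1}$ contains the image of a cell under $M_0$, so by (SP2) it has a nonzero projection on every cell. The group generated is therefore irreducible, and it is generated by transvections.

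If a transvection $x\mapsto x+\alpha(x)v$ preserves a nondegenerate alternating form $\omega$, then $\alpha=\omega(v,\cdot)$. Since $\Lambda$ contains two different transvections with the same $v$, it preserves no such form. We conclude by (K4).
\end{proof}

\medskip
\noindent\textbf{Recovering local gates from the round keys.} We turn to Theorem \ref{theorem:SPN}. Note that $R\in G$, since $R$ is a product of linear maps and of maps acting on a single cell. Define $T_j=R^{-j}TR^j$ for $j\in\mathbb Z$. For a set $U$ of wires, let $K_U=\Alt(\F_2^U)$, and put
\begin{equation*}
\mathcal A=\prod_{U\text{ cell}}K_U,\qquad\mathcal K=\prod_{U\text{ column}}K_U,\qquad\mathcal K'=P^{-1}\mathcal KP .
\end{equation*}
We say that a group is \emph{boundedly generated} by some subgroups if each of its elements is a product of at most $C(b,r)$ of their elements. If a finite group $K$ is generated by two subgroups, each of its elements is an alternating product of $2|K|$ elements of these subgroups. Such words can be run in parallel, so the same length works for every direct power of $K$.

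\smallskip
The linear map $MP$ normalizes $T$, so $T_1=\Sigma^{-1}T\Sigma$. By (SP1), $\mathcal A$ is boundedly generated by $T_0$ and $T_1$. Since $\Sigma$ and $P$ normalize $\mathcal A$, the group $M\mathcal AM^{-1}=R\mathcal AR^{-1}$ is boundedly generated by $T_{-1}$ and $T_0$. By Lemma \ref{lemma:column}, $\mathcal K$ is then boundedly generated by $T_{-1}$, $T_0$ and $T_1$. Finally, $M$ normalizes $\mathcal K$ and $\Sigma$ normalizes $\mathcal K'$. Hence $\mathcal K'=R^{-1}\mathcal KR$, and this group is boundedly generated by $T_0$, $T_1$ and $T_2$. It follows from (P2) that
\begin{equation}\label{eq:keys}
h_{\mathcal K}+h_{\mathcal K'}\le C(b,r)\sum_{j=-1}^2h_{T_j}.
\end{equation}

\medskip
\noindent\textbf{Contraction over four rounds.} Let $\mathcal U$ be the list of the columns and of their preimages under $P$. In each $U\in\mathcal U$, order the wires and add rate $1$ to each triple $e$ of consecutive wires. These triples satisfy $G_e\subset K_U$, and by (SP3) they connect $[n]$. Theorem \ref{theorem:gap} therefore gives
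\begin{equation*}
br\sum_{U\in\mathcal U}h_{K_U}\ge H\ge c\,h_G .
\end{equation*}
Each $K_U$ commutes with all but at most $r$ of the others. By (K3) and (P1), we get $\norm{\Pi_{\mathcal K}\Pi_{\mathcal K'}h_G}\le\theta_1$ for some $\theta_1=\theta_1(b,r)<1$, and hence $h_{\mathcal K}+h_{\mathcal K'}\ge(1-\theta_1)h_G$. Combining this with \eqref{eq:keys} and conjugating by $R$, we find that $\sum_{j=0}^3h_{T_j}\ge\gamma\,h_G$ for some $\gamma=\gamma(b,r)>0$. Since
\begin{equation*}
(R\,\Pi_T)^4=R^4\,\Pi_{T_3}\Pi_{T_2}\Pi_{T_1}\Pi_{T_0},
\end{equation*}
a last application of (K3), with $D=3$, gives $\norm{(R\,\Pi_T)^4h_G}\le\theta:=(1+\gamma/9)^{-1/2}$. The expectation of the cipher \eqref{eq:cipher} is $(R\,\Pi_T)^s$, so \eqref{eq:criterion} completes the proof of Theorem \ref{theorem:SPN}. \qed

\section{Conclusion}

We have shown that the relaxation of a random reversible circuit is limited, up to an absolute constant, by only two quantities: the rate at which gates cross its weakest cut, and the total rate at which nonlinear gates are applied. The positions of the nonlinear gates and the number $k\ge4$ of inputs play no further role. This gives the order $1/n$ for the gap of the standard models, and a gap of constant order for a sweep of any connected circuit of bounded degree that contains a three-bit gate. The argument follows the scheme of \cite{BonTan}, with the affine relations among the inputs in place of the conserved concentrations.

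\smallskip
Several questions remain. A factor $\log k$ separates the number of gates in Theorem \ref{theorem:circuits} from the lower bound of Remark \ref{remark:sharp}. The constant in Theorem \ref{theorem:SPN} is uniform in $n$ and $k$, but our proof makes it very large in terms of $b$ and $r$. The theorem therefore says nothing about the ten rounds of AES-128, and it does not model the key schedule. It would be interesting to obtain a constant of practical size, and to treat dense linear layers that do not act on columns of bounded length.

\end{document}
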